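\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\be}{\mathbf e}
\newcommand{\bt}{\mathbf t}
\newcommand{\e}{\varepsilon}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Lip}{Lip}
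\DeclareMathOperator{\dist}{dist}

\title{Stability of Periodic Wave Trains on Exponentially Large Domains and Timescales in Stochastic Reaction-Diffusion Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that diffusively stable wave trains with a genuinely nonlinear dispersion relation are metastable under noise that acts on the entire one-dimensional domain. For noise of strength $\sigma$ the pattern survives for a time $\exp(\kappa/\sigma^2)$, uniformly over rings of length up to $\exp(\kappa/\sigma)$. In this regime there is no usable spectral gap, and the nonlinear phase dynamics is not a perturbation of the linear one. The proof constructs a substitute for the comparison principle, valid for general systems, and combines it with the regularizing effect of Hamilton-Jacobi equations on all dyadic timescales.
\end{abstract}

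\section{Introduction}\label{sec:int}

This paper concerns the stochastic reaction-diffusion system
\begin{equation}\label{eq:spde}
dU=\big[D\partial_{xx}U+f(U)+\sigma^2b(U)\big]\,dt+\sigma g(U)\,dW^Q_t
\end{equation}
for $U(x,t)\in\R^{\mathsf n}$, posed on a ring $\R/L\Z$ of length $L\ge1$. The process $W^Q$ is a cylindrical $Q$-Wiener process on $L^2(\R/L\Z;\R^{\mathsf k})$, of which we only require that $Q$ has operator norm at most one. This admits space-time white noise as well as translation-invariant colored noise. The term $\sigma^2b$ leaves room for a Stratonovich correction. We work with continuous mild solutions and view them as $L$-periodic functions on $\R$.

We assume that for $\sigma=0$ the system on $\R$ has a \emph{wave train} $\Phi_1(x-c_1t)$. Its profile is nonconstant and periodic, and we scale the minimal period to one. Our first two conditions are standard.
\begin{itemize}
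\item[(hF)] The eigenvalues of the matrix $D$ have positive real part. The function $f$ is smooth and bounded, with bounded derivatives of all orders, while $b$ and $g$ are bounded and Lipschitz.\footnote{On the ring we stop the solution before it leaves a bounded set, so these global bounds can be arranged by a cut-off.}
\item[(hS)] There is $\beta>0$ so that for $|\theta|\le\pi$ the spectrum of
\[
\cL(\theta)=D(\partial_x+i\theta)^2+c_1(\partial_x+i\theta)+f'(\Phi_1)
\]
on $L^2(\R/\Z)$ has real part at most $-\beta\theta^2$. Zero is an algebraically simple eigenvalue of $\cL(0)$ and is its only spectrum on the imaginary axis.
\end{itemize}
By the implicit function theorem, the wave train belongs to a smooth family $\Phi_p(x-c(p)t)$ parametrized by the period $p\approx1$. Our last condition is genuine nonlinearity.
\begin{itemize}
\item[(hN)] We have $c''(1)\ne0$. Equivalently, the dispersion relation $\omega(k)=kc(1/k)$ satisfies $\omega''(1)\neq0$.
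\end{itemize}
For example, (hS) and (hN) hold for the plane waves of small nonzero wavenumber in the complex Ginzburg-Landau equation $A_t=(1+i\alpha_1)A_{xx}+A-(1+i\alpha_2)|A|^2A$ whenever $1+\alpha_1\alpha_2>0$ and $\alpha_1\neq\alpha_2$.

On a long ring, distant parts of the pattern are expected to drift out of phase, so a single phase shift cannot track $U$. We therefore measure the distance to the pattern locally, by
\[
\dist_x(U)=\inf_{\gamma\in\R}\ \sup_{|y-x|\le2}|U(y)-\Phi_1(y-\gamma)|,\qquad \dist(U)=\sup_x\dist_x(U),
\]
and study the stopping time
\[
t_{\rm st}(\eta)=\inf\{t\ge0:\dist(U(t))>\eta\}.
\]
For small $\eta$, no crest is created or destroyed anywhere on the ring before this time. Our main result shows that $t_{\rm st}$ is exponentially large, even when the number of crests is exponentially large too.

\begin{thm}\label{thm:main}
Assume (hF), (hS) and (hN). There are constants $K\ge1$, $\kappa>0$ and $\eta_0\in(0,e^{-1})$ with the following property. For all $L\ge1$, $0<\eta<\eta_0$, $\sigma>0$ and all continuous initial conditions with
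\begin{equation}\label{eq:cond}
\sigma\ln(L/\eta)\le\kappa\eta,\qquad \dist(U(0))\le\kappa\eta,
\end{equation}
we have
\begin{equation}\label{eq:main}
P\big(t_{\rm st}(\eta)<T\big)\le KLT\exp\big[-\kappa\eta^6/\sigma^2\big]\qquad\text{for all }T\ge1.
\end{equation}
\end{thm}

The order $\sigma^{-2}$ in the exponent is optimal. Indeed, take $Q=I$ and a constant $g\ne0$. For a suitable test function $\varphi$, the increments $\ip{U(n+1)-U(n),\varphi}$ equal $\sigma\xi_n+\cO(1)$ and remain bounded while $n+1\le t_{\rm st}$, where the $\xi_n$ are independent copies of a nondegenerate Gaussian. Hence $E\,t_{\rm st}\le e^{C/\sigma^2}$.

The proof also determines the large-scale motion of the crests. They obey Whitham's equation, also after it has formed shocks.

\begin{thm}\label{thm:whit}
In the setting of Theorem \ref{thm:main}, the following holds outside an event whose probability obeys the bound \eqref{eq:main}. For each integer $0\le n\le T$ there are crest positions $(X_j(n))_{j\in\Z}$ with
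\[
|X_{j+1}(n)-X_j(n)-1|\le\eta,\qquad \sup_{|x|\le2}|U(X_j(n)+x,n+1)-\Phi_1(x)|\le\eta .
\]
If $\mathcal X(y,t)$ denotes the viscosity solution of $\partial_t\mathcal X=c(\partial_y\mathcal X)$ that starts from the linear interpolation of $j\mapsto X_j(n)$, then
\[
\sup_j|X_j(n+t)-\mathcal X(j,t)|\le K\big(\sigma^2t+t^{4/5}\big)
\]
for all integers $t\ge0$ with $n+t\le T$.
\end{thm}

On the full line, nondegenerate homogeneous noise immediately produces a large fluctuation somewhere, so the result has to be local in space.

\begin{cor}\label{cor:line}
Assume (hF), (hS) and (hN), and consider \eqref{eq:spde} on $\R$ with $\nrm Q\le1$. Fix $0<\eta<\eta_0$ and a continuous $U(0)$ with $\nrm{U(0)-\Phi_1}_\infty\le\kappa\eta/2$, and put $T=\exp[\kappa\eta/(8\sigma)]$. For all sufficiently small $\sigma$ we have
\[
P\Big(\sup_{0\le t\le T}\ \sup_{|x|\le T}\dist_x(U(t))>\eta\Big)\le\exp\big[-\kappa\eta^6/(100\sigma^2)\big].
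\]
\end{cor}

\paragraph{Stochastic waves}
Our starting point is the work of Hamster and Hupkes \cite{HH}, who tracked a single front or pulse for a time $\exp(\kappa/\sigma)$. MacLaurin \cite{Mac} and Adams and MacLaurin \cite{AM} obtained exponentially long times for other patterns with finitely many neutral directions, and van den Bosch and Hupkes \cite{BH1} treated planar waves on cylinders. These results rely on a spectral gap. For a wave train on a ring this gap is of order $L^{-2}$, so they do not give bounds that are uniform in $L$. The closest result without a gap is \cite{BH2}, on planar waves in $\R^d$. The noise there is localized in the transverse directions, and the timescales are exponential only for $d\ge5$. We know of no earlier result that gives exponentially long lifetimes, uniformly on large domains, for a one-dimensional periodic pattern forced everywhere.

\paragraph{Wave trains}
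The deterministic stability theory goes back to Schneider \cite{Sch}. It has been extended to phase offsets \cite{SSSU,JNRZ,IS}, to bounded perturbations by de Rijk \cite{dR}, and to large bounded phase modulations by Alexopoulos and de Rijk \cite{AdR}. These proofs use the decay in time of the wavenumber perturbation, which persistent forcing destroys.

To leading order the phase solves a viscous Hamilton-Jacobi equation \cite{DSSS}. With noise, one formally obtains the Kardar-Parisi-Zhang equation
\begin{equation}\label{eq:kpz}
h_t=ah_x+\nu h_{xx}+qh_x^2+\sigma\cdot\text{noise},\qquad q=\tfrac12c''(1).
\end{equation}
The linear theory predicts phase fluctuations of size $\sigma t^{1/4}$. The quadratic term therefore becomes dominant at times $\sigma^{-4}$ and lengths $\sigma^{-2}$. Physical arguments and simulations indicate that a strongly nonlinear regime follows, which is ended by phase slips only after an exponentially long time \cite{HSAD,HSD}. Theorem \ref{thm:main} establishes this separation of scales for wave trains.

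\paragraph{Obstructions}
Equation \eqref{eq:kpz} has a comparison principle and a Cole-Hopf transform. The system \eqref{eq:spde} has neither, and the errors made in reducing it to \eqref{eq:kpz} are too large to be carried over exponentially long times. Our main tool is a replacement for the comparison principle. To see the idea, let $h$ solve $h_t=\nu h_{xx}+H(h_x)$, and let $y=h-ux-tH(u)$ be its deviation from a plane wave. Ignoring integrability, we find
\begin{equation}\label{eq:toy}
\frac{d}{dt}\int e^{\Lambda y}\,dx\le-\big(\nu\Lambda^2-C|\Lambda|\big)\int y_x^2e^{\Lambda y}\,dx .
\end{equation}
For large $|\Lambda|$ the functional decreases, and it controls the extrema of $y$ up to logarithmic errors. Since \eqref{eq:toy} is an energy estimate with strict dissipation, a corrected version of it survives for systems. The price of the noise is a growth rate $\cO(\sigma^2)$.

\paragraph{Dyadic regularization}
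Over a time $t$ we can thus compare the phase with the solution of a convex Hamilton-Jacobi equation, up to an error $\e(t)$. Such an equation converts an error $\e(t)$ in the phase into an error $\sqrt{\e(t)/t}$ in its slope. Restarting the comparison on each dyadic timescale and adding the slope errors gives the factor $\sigma\ln L$ in \eqref{eq:cond}. This mechanism was found, in Lagrangian form, by Khanin, Khmelev and Sobolevskii \cite{KKS} for Hamilton-Jacobi equations with a bounded potential. Passing from large to small scales in this way is also familiar from homogenization \cite{AL}.

\paragraph{Scope and outlook}
Condition (hN) excludes stationary Turing patterns, for which $c\equiv0$. We do not claim that the power $\eta^6$ or the length $\exp(\kappa\eta/\sigma)$ is optimal. The logarithmic loss is sharp for the problem in \cite{KKS}, which suggests that longer rings require the homogeneity of the noise. We never use that property.

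\paragraph{Organization}
In \S\ref{sec:prlm} we rewrite \eqref{eq:spde} as a lattice system for the crests. The comparison principle and the resulting long-time bounds are obtained in \S\ref{sec:sup}. Shorter times are handled by a pathwise argument in \S\ref{sec:det}, and the two are combined in \S\ref{sec:nls}.

\section{Preliminaries}\label{sec:prlm}

The constants $C$ and $\kappa$, and those implied by $\lesssim$ and $\cO$, depend only on $D,f,b,g,\Phi_1$ and may change from line to line. After a reflection in $x$ we may assume $q=\frac12c''(1)>0$. We always take $\sigma\le1$. We write
\[
\Pi(v)=\int_0^1v\cdot\Phi_1'\,dx,\qquad |v|_y=\sup_xe^{-|x-y|}|v(x)|,
\]
and translate the profiles so that $\Pi(\Phi_p)=0$. This is possible since $\Pi(\Phi_1)=0$ and $\Pi(\Phi_1')>0$. Finally, $S_t$ is the flow of \eqref{eq:spde} on $\R$ with $\sigma=0$, and $\cL_p=D\partial_{xx}+c(p)\partial_x+f'(\Phi_p)$.

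\subsection{Crest coordinates}

\begin{lem}\label{lem:flow}
Fix $R>0$. For $p$ near one and continuous $v$ we have $\nrm{e^{\cL_p}v}_{C^3[-R,R]}\lesssim|v|_0$. If $\nrm v_\infty\le R$, then also
\[
\sup_{0\le t\le1}|S_t(\Phi_p+v)-S_t\Phi_p|_0\lesssim|v|_0,\qquad
\nrm{S_1(\Phi_p+v)(\cdot+c(p))-\Phi_p-e^{\cL_p}v}_{C^3[-R,R]}\lesssim|v|_0^2 .
\]
The constants depend on $R$, and the same bounds hold for all translates of $\Phi_p$.
\end{lem}
\begin{proof}
The kernel of $e^{tD\partial_{xx}}$ and its derivatives obey Gaussian bounds. The usual smoothing estimates therefore hold in the supremum norms with weights $e^{-|x|}$ and $e^{-2|x|}$. Gronwall's inequality and a parabolic bootstrap bound both the linear and the nonlinear perturbation by $C|v|_0$ in the first norm for $t\le1$, and likewise each of their derivatives for $\frac12\le t\le1$. Their difference solves the linear equation with a source that is quadratic in the nonlinear perturbation. The same argument in the second norm bounds it by $C|v|_0^2$.
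\end{proof}

Let $Z$ be the Hilbert space $\R\times H^2((-2,2);\R^{\mathsf n})$ and put $\be_0=(1,0)$. We identify elements of $Z$ with constant sequences. For a sequence $z_j=(h_j,w_j)$ in $Z$ we write
\[
(\nabla h)_j=h_{j+1}-h_j,\qquad \partial z=(\nabla h,w),\qquad \ip z_j=\sum_ke^{-|k|/4}|z_{j-k}| .
\]
To a function $Y\in H^2_{\rm loc}$ and a real sequence $X$ we associate, for each $p$, the coordinates
\[
z^{[p]}_j=\big(X_j-jp,\ Y(X_j+\cdot)-\Phi_p\big),\qquad r^{[p]}=\partial z^{[p]} .
\]
We call $(Y,X)$ a \emph{$\delta$-train} if $\nrm{r^{[1]}}_\infty\le\delta$.

Pick a smooth $\chi$ supported in $(-1,1)$ whose integer translates sum to one. To first order, one passes between sequences and functions by the maps
\[
\cD_pz=\sum_j\chi(\cdot/p-j)\,[w_j-h_j\Phi_p'](\cdot-jp),\qquad
(\cE_pv)_j=\big(\gamma_j,\ v(jp+\cdot)+\gamma_j\Phi_p'\big),
\]
where $\gamma_j=-\Pi(v(jp+\cdot))/\Pi(\Phi_p')$. Note that $\cD_p\cE_p=I$. We define
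\[
\cA_p=\cE_pe^{\cL_p}\cD_p,\qquad \cN_p\zeta=(\cE_pe^{\cL_p}\zeta)_0 .
\]
Then $\cA_p$ is a convolution, $(\cA_pz)_j=\sum_kA_{p,k}z_{j-k}$. Lemma \ref{lem:flow}, Duhamel's formula for the $p$-derivative and the identity $\cL_p\Phi_p'=0$ give
\begin{equation}\label{eq:A}
\nrm{A_{p,k}}\lesssim e^{-|k|/2},\quad \nrm{A_{p,k}-A_{p',k}}\lesssim|p-p'|e^{-|k|/2},\quad \cA_p\be_0=\be_0,\quad |\cN_p\zeta|\lesssim|\zeta|_0 .
\end{equation}

The next result linearizes one time step around \emph{any} nearby member of the family. The remainder involves the spacings of the crests, but not their displacements.

\begin{lem}\label{lem:step}
There is $\delta_*>0$ so that the following holds. Let $(Y,X)$ be a $\delta_*$-train and let $\zeta$ be continuous with $\nrm\zeta_\infty\le\delta_*$. Put $Y^+=S_1(Y+\zeta)$, and let $X_j^+$ be the zero of $x\mapsto\Pi(Y^+(x+\cdot))$ nearest to $X_j+c(1)$. For $|p-1|\le\delta_*$, the coordinates $z=z^{[p]}$, $r=r^{[p]}$ of $(Y,X)$ and the corresponding coordinates $z^+$ of $(Y^+,X^+)$ satisfy
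\begin{equation}\label{eq:step}
z_j^+-c(p)\be_0=(\cA_pz)_j+\cN_p[\zeta(X_j+\cdot)]+\cO\big(\ip r_j^2+|\zeta|_{X_j}^2\big).
\end{equation}
\end{lem}
\begin{proof}
Since $\cA_p\be_0=\be_0$, we may translate and relabel so that $j=0$ and $X_0=0$. Then $|z_i|\lesssim e^{|i|/4}\ip r_0$. Put $v=Y-\Phi_p$ and let $|x-ip|<p$. If $|h_i|\le\frac12$, then $Y(x)=[\Phi_p+w_i](x-ip-h_i)$. As $H^2\subset C^1$, this gives
\[
v(x)=[w_i-h_i\Phi_p'](x-ip)+\cO(|z_i|^2),\qquad |v(x)|\lesssim|z_i| .
\]
If $|h_i|>\frac12$, both statements hold because $v$ is bounded. Hence $|v|_0\lesssim\ip r_0$ and $|v-\cD_pz|_0\lesssim\ip r_0^2$. Lemma \ref{lem:flow} now shows that $Y^+(c(p)+\cdot)=\Phi_p+v^+$, where in $C^3[-4,4]$ we have
\[
\nrm{v^+}\lesssim\ip r_0+|\zeta|_0,\qquad v^+=e^{\cL_p}(\cD_pz+\zeta)+\cO(\ip r_0^2+|\zeta|_0^2).
\]
For small $\delta_*$, the function $\gamma\mapsto\Pi((\Phi_p+v^+)(\gamma+\cdot))$ has exactly one zero in a fixed neighborhood of the origin. This zero is $\cO(\nrm{v^+})$ and equals $X_0^+-c(p)$. A Taylor expansion in $\gamma$ gives $z_0^+-c(p)\be_0=(\cE_pv^+)_0+\cO(\nrm{v^+}^2)$.
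\end{proof}

Apply \eqref{eq:step} to $Y=\Phi_{p+u}$, $X_j=j(p+u)$, $\zeta=0$, and let $u\to0$. This yields
\begin{equation}\label{eq:tangent}
\cA_p\bt=\bt+c'(p)\be_0,\qquad \bt_j=(j,\partial_p\Phi_p).
\end{equation}
We write $\be_1=\partial\bt=(1,\partial_p\Phi_p)$.

\subsection{Semigroup bounds}

We often suppress $p$. The symbol $A(\theta)=\sum_kA_ke^{-ik\theta}$ is analytic and bounded for $|\mathrm{Im}\,\theta|\le\frac13$. The symbol of $\partial$ is $\hat\partial(\theta)=\mathrm{diag}(e^{i\theta}-1,I)$. In block form we set
\[
B(\theta)=\hat\partial A\hat\partial^{-1}=\begin{pmatrix}A_{hh}&(e^{i\theta}-1)A_{hw}\\ (e^{i\theta}-1)^{-1}A_{wh}&A_{ww}\end{pmatrix}.
\]
Since $A_{wh}(0)=0$, this is analytic in the same strip. It is the symbol of a convolution $\cB$ with $\partial\cA=\cB\partial$. The first component of $r\in Z$ is denoted by $r^{(1)}$.

\begin{lem}\label{lem:spec}
For each sufficiently small $\theta_0>0$ there is $\rho\in(0,1)$ so that, uniformly for $p$ sufficiently close to one, both symbols $\mathbb A\in\{A,B\}$ have the following properties.
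\begin{itemize}
\item[(i)] For complex $|\theta|\le2\theta_0$ we have $\mathbb A(\theta)^n=\mu(\theta)^nP_{\mathbb A}(\theta)+\cO(\rho^n)$, with analytic rank-one projections $P_{\mathbb A}$ and
\[
\ln\mu(\theta)=ia\theta-\nu\theta^2+\cO(|\theta|^3),\qquad a=c'(p),\qquad \nu\ge\beta/2 .
\]
\item[(ii)] On a complex neighborhood of $\{\theta\in\R:\theta_0\le|\theta|\le\pi\}$ we have $\mathbb A(\theta)^n=\cO(\rho^n)$.
\item[(iii)] We have $P_A(0)z=(\lambda z)\be_0$ for a functional $\lambda$ with $\lambda\be_0=1$, and $P_B(0)r=r^{(1)}\be_1$.
\end{itemize}
\end{lem}
\begin{proof}
Take $p=1$ and real $\theta$. The maps $\cD_1$ and $\cE_1$ act boundedly between sequences $e^{ij\theta}z_0$ and $H^2_{\rm loc}$ functions with $v(x+1)=e^{i\theta}v(x)$. On the latter, $e^{\cL_1}$ is compact and conjugate to $e^{\cL(\theta)}$. Since $\cD_1\cE_1=I$, the operator $A(\theta)$ is compact and has the same nonzero eigenvalues as $e^{\cL(\theta)}$, with multiplicities. The same holds for $B(\theta)$, by similarity if $\theta\ne0$ and by the triangular structure if $\theta=0$.

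Now (hS) and analytic perturbation theory give (i) and (ii), except for the value of $a$. Here $\mu(0)=1$ by \eqref{eq:A}, and $a,\nu$ are real because the kernel is real. Statement (iii) holds because $A(0)\be_0=\be_0$, $B(0)\be_1=\be_1$ and the first row of $B(0)$ is $(1,0)$. Applying $\lambda$ to \eqref{eq:tangent} at $j=0$ gives $-\lambda\sum_kkA_k\be_0=c'(p)$, so $\mu'(0)=\lambda A'(0)\be_0=ic'(p)$.
\end{proof}

For $p=1$ we introduce the heat kernel $G_t(x)=(4\pi\nu t)^{-1/2}e^{-(x+at)^2/(4\nu t)}$. In convolutions with $G_t$, bounded sequences are read as step functions.

\begin{lem}\label{lem:heat}
Let $p=1$ and $n\ge1$. For bounded sequences $z$ and $r$ we have, uniformly on $\Z$,
\begin{gather}
\cA^nz=(G_n*\lambda z)\be_0+\cO(n^{-1/2}\nrm z_\infty),\qquad
\cB^nr=(G_n*r^{(1)})\be_1+\cO(n^{-1/2}\nrm r_\infty),\label{eq:h1}\\
\nrm{\cB^n\partial z}_\infty\lesssim n^{-1/2}\nrm z_\infty .\label{eq:h2}
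\end{gather}
If only $\partial z$ is bounded and $h$ is the linear interpolation of the first component of $z$, then
\begin{equation}\label{eq:h3}
\cA^nz=(G_n*h)\be_0+\cO(\nrm{\partial z}_\infty).
\end{equation}
\end{lem}
\begin{proof}
We may take $n$ large. The kernel of the $n$-th power is $\mathbb A^{(n)}_k=\frac1{2\pi}\int_{-\pi}^\pi e^{ik\theta}\mathbb A(\theta)^nd\theta$. In this integral and in the Fourier integral for $G_n(k)$, shift the contour to $\mathrm{Im}\,\theta=\pm n^{-1/2}$, with the sign of $k+an$. For $|\mathrm{Re}\,\theta|\le\theta_0$, Lemma \ref{lem:spec} gives
\[
\big\lVert e^{ik\theta}\big(\mu^nP_{\mathbb A}(\theta)-e^{n(ia\theta-\nu\theta^2)}P_{\mathbb A}(0)\big)\big\rVert
\lesssim(|\theta|+n|\theta|^3)\,e^{-\nu n(\mathrm{Re}\,\theta)^2/2}e^{-|k+an|/\sqrt n}.
\]
All other contributions are $\cO(e^{-\kappa n}e^{-|k+an|/\sqrt n})$. Integrating, we obtain
\[
\nrm{\mathbb A^{(n)}_{\lfloor x\rfloor}-G_n(x)P_{\mathbb A}(0)}\lesssim n^{-1}e^{-|x+an|/\sqrt n},\qquad x\in\R .
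\]
This implies \eqref{eq:h1}, and \eqref{eq:h2} follows because $\nrm{G_n'}_{L^1}\lesssim n^{-1/2}$. To prove \eqref{eq:h3} at a site $j$, subtract the constant $h(j+an)\be_0$ from $z$. Then $|z_{j-k}|\lesssim(1+|k+an|)\nrm{\partial z}_\infty$, and the same kernel bound applies.
\end{proof}

\subsection{Moment estimates and tail bounds}

The noise enters only through the deviations $\zeta(n,t)=U(n+t)-S_tU(n)$, for integers $n\ge0$ and $t\in[0,1]$. We abbreviate $\zeta(n)=\zeta(n,1)$ and write $E_n$ for the conditional expectation given $\cF_n$.

\begin{lem}\label{lem:noise}
For all $n$ and $y$ we have
\begin{equation}\label{eq:noise}
E_n\exp\Big[\kappa\sigma^{-2}\sup_{0\le t\le1}|\zeta(n,t)|_y^2\Big]\le2,\qquad \nrm{E_n\zeta(n)}_\infty\lesssim\sigma^2 .
\end{equation}
In particular, $P(\sup_t\nrm{\zeta(n,t)}_\infty>\vartheta)\le4Le^{-\kappa\vartheta^2/\sigma^2}$ for all $\vartheta>0$.
\end{lem}
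\begin{proof}
Put $\mathcal Z(t)=\int_n^{n+t}e^{(n+t-s)D\partial_{xx}}g(U(s))\,dW^Q_s$. Since $g$ and $Q$ are bounded, the Burkholder-Davis-Gundy inequality and the Gaussian kernel bounds give
\[
\big(E_n|\mathcal Z(x,t)-\mathcal Z(x',t')|^{k}\big)^{1/k}\lesssim\sqrt k\,\big(|t-t'|^{1/4}+|x-x'|^{1/2}\big)
\]
for all $k\ge2$, uniformly in $L\ge1$. As in \cite{HH}, we turn this into a supremum bound by chaining \cite[Thm.~3.2]{Dir}: the supremum of $|\mathcal Z|$ over any unit square is conditionally sub-Gaussian, with a uniform constant. By the triangle inequality for the sub-Gaussian norm, so is $\sup_t|\mathcal Z(t)|_y$. Gronwall's inequality gives $\sup_t|\zeta(n,t)|_y\lesssim\sigma\sup_t|\mathcal Z(t)|_y+\sigma^2$, which proves the first bound and the tail estimate.

The function $v(t)=E_n\zeta(n,t)$ is a mild solution of
\[
v_t=Dv_{xx}+f'(S_tU(n))v+\cO\big(E_n|\zeta(n,t)|^2+\sigma^2\big),\qquad v(0)=0 .
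\]
The source is $\cO(\sigma^2)$, which proves the second bound.
\end{proof}

We now fix the setting of the remaining sections. Let $0<\delta\le\delta_0$, where $\delta_0\le\delta_*$ is a small constant. The $\cF_n$-measurable functions $Y(n)=S_1U(n)$ satisfy $Y(n+1)=S_1(Y(n)+\zeta(n))$. We impose the following condition, which is verified in \S\ref{sec:nls}.
\begin{itemize}
\item[(hX)] There are an integer $N\le2L$ and a sequence $X(0)$ with $X_{j+N}(0)=X_j(0)+L$ such that $(Y(0),X(0))$ is a $\delta$-train.
\end{itemize}
Lemma \ref{lem:step} then defines $X(n)$ recursively, with the same periodicity. Let $n_*$ be the first $n\ge1$ for which $\nrm{\zeta(n-1)}_\infty>\delta^3$ or $(Y(n),X(n))$ is not a $\delta$-train. This is a stopping time. For $n<n_*$ we write $r(n)$ for the coordinates $r^{[1]}$ of $(Y(n),X(n))$. The \emph{phase} $h(n)=h(n,\cdot)$ is the linear interpolation of
\[
h(n,j)=X_j(n)-j-nc(1).
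\]
It is $\delta$-Lipschitz. Finally, we put $H(u)=c(1+u)-c(1)$ and assume that $H''\ge q$ on $[-\delta_0,\delta_0]$.

\section{Supremum bounds for the phase}\label{sec:sup}

In this section we compare the phase with solutions of $h_t=H(h_x)$. The function $\ell(v)=\max_{|u|\le\delta}(uv-H(u))$ is of class $C^{1,1}$, with $|\ell'|\le\delta$ and $0\le\ell''\le1/q$. It is affine with slope $\pm\delta$ outside $[H'(-\delta),H'(\delta)]$. The viscosity solution with $\delta$-Lipschitz data $\varphi$ is given by the Hopf-Lax formula
\begin{equation}\label{eq:HL}
\cW_t\varphi(x)=\sup_y\Big[\varphi(y)-t\ell\Big(\frac{y-x}t\Big)\Big]=\max_{H'(-\delta)\le v\le H'(\delta)}\big[\varphi(x+tv)-t\ell(v)\big].
\end{equation}

\begin{prop}\label{prop:long}
Assume (hX). For every $T\ge1$ there is an event $\Omega_T$ with $P(\Omega_T^c)\lesssim LTe^{-\kappa/\sigma^2}$ on which the following holds for all integers $0\le n\le T$ and $t\ge1$ with $n+t<n_*$. There is a constant $V$ such that, for all $j\in\Z$, all $|u|\le\delta$ and both signs,
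\begin{equation}\label{eq:comp}
\pm\big[h(n+t,j)-tH(u)\big]\le\max_{|i-j|\le Vt}\pm\big[h(n,i)-(i-j)u\big]+C(\sigma^2t+t^{2/3}).
\end{equation}
In addition,
\begin{equation}\label{eq:long}
\nrm{h(n+t)-\cW_th(n)}_\infty\lesssim\sigma^2t+t^{4/5}.
\end{equation}
\end{prop}

The bound \eqref{eq:comp} is our comparison principle: up to a small error, the crests cannot overtake those of an exact wave train of period $1+u$. It is proved in \S\ref{sec:form}--\ref{sec:exp}, with a deterministic $V$ that depends only on the system. We deduce \eqref{eq:long} in \S\ref{sec:bar}.

\subsection{A quadratic Lyapunov form}\label{sec:form}

Fix $p$ near one and consider $y=\lambda z$ and $r=\partial z$. We have $\nabla y=\cK r$, where $\cK r=r^{(1)}+\lambda(0,\nabla w)$. The symbol $\lambda(A(\theta)-I)$ vanishes at $\theta=0$. Since $\lambda A'(0)\be_0=ia$, the analytic symbol $(e^{i\theta}-1)^{-1}\lambda(A(\theta)-I)-a\lambda$ annihilates $\be_0$ at $\theta=0$, so it factors through $\hat\partial(\theta)$. There is hence a convolution $\cC$ with
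\begin{equation}\label{eq:cons}
\lambda(\cA-I)z=d(r):=a\cK r+\nabla\cC r .
\end{equation}
We define a self-adjoint convolution $\cJ$ on $\ell^2(\Z;Z)$ by
\begin{equation}\label{eq:J}
\ip{r,\cJ r}=\sum_j\Big[\tfrac12d(r)_j^2-\tfrac a2(\cK r)_j^2-(\cK r)_j(\cC r)_{j+1}\Big].
\end{equation}
All convolutions in this section have bounded analytic symbols for $|\mathrm{Im}\,\theta|\le\frac13$, so their kernels are $\cO(e^{-|k|/3})$.

\begin{lem}\label{lem:lyap}
There is $\gamma_0>0$ so that for each $p$ near one there is a self-adjoint convolution $\cP$, with a kernel that is $\cO(e^{-|k|/3})$ uniformly in $p$, that satisfies
\[
\cJ+\cB^*\cP\cB-\cP\le-\gamma_0 .
\]
\end{lem}
\begin{proof}
For finitely supported $z$, summation by parts and \eqref{eq:cons} give
\[
\ip{\partial z,\cJ\partial z}=\tfrac12\big(\nrm{\lambda\cA z}_{\ell^2}^2-\nrm{\lambda z}_{\ell^2}^2\big).
\]
The same identity hence holds for the symbols. We insert the eigenvector $\be(\theta)$ of $A(\theta)$ for $\mu(\theta)$ with first component one, and divide by $|e^{i\theta}-1|^2$. The vector $\hat\partial\be(\theta)/(e^{i\theta}-1)$ is the corresponding eigenvector of $B(\theta)$ with first component one, so it tends to $\be_1$. The symbol $J$ of $\cJ$ therefore satisfies
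\[
\ip{\be_1,J(0)\be_1}=\lim_{\theta\to0}\frac{|\mu(\theta)|^2-1}{2\theta^2}=-\nu<0 .
\]
By continuity we can choose $\gamma_0,\theta_0>0$ so that the form $J(\theta)+2\gamma_0$ is nonpositive on the range of $P_B(\theta)$, for real $|\theta|\le\theta_0$ and $p$ near one. Lemma \ref{lem:spec} then shows that
\[
\cJ_k:=(\cB^k)^*(\cJ+2\gamma_0)\cB^k\le C\rho^k .
\]
For $\cP=\sum_{k<k_0}\big(1-\frac{k+1}{k_0}\big)\cJ_k$ we find
\[
\cJ+2\gamma_0+\cB^*\cP\cB-\cP=\frac1{k_0}\sum_{k<k_0}\cJ_k\le\frac C{k_0},
\]
and it remains to take $k_0$ large.
\end{proof}

\subsection{Estimates for the exponential functional}\label{sec:exp}

Let $p=1+u$ with $|u|\le\delta$. At a time $n<n_*$ we use the coordinates $z^{[p]}$ and $r=r^{[p]}$, so that $\nrm r_\infty\lesssim\delta$, and we put
\begin{equation}\label{eq:y}
y_j=\lambda z_j^{[p]}-nc(p)=h(n,j)-ju-nH(u)+\cO(\delta).
\end{equation}
For a real parameter $\Lambda$ and a positive weight $\psi$ we define
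\[
m_j=\psi_je^{\Lambda y_j},\qquad s_j=m_j^{1/2}r_j,\qquad I=\sum_jm_j+\Lambda^2\ip{s,\cP s}.
\]
If $m$ is summable and $|\Lambda|\delta$ is small, then $\frac12\sum m_j\le I\le2\sum m_j$. A superscript $+$ refers to time $n+1$ and a second weight $\psi^+$. We write $\zeta=\zeta(n)$ and $\xi_j=\lambda\cN_p[\zeta(X_j+\cdot)]$.

\begin{lem}\label{lem:energy}
There are constants $\epsilon\in(0,\frac12)$ and $\Lambda_*,C_1\ge1$ so that the following holds for $\Lambda=\pm\Lambda_*$ and $\delta\le\epsilon/\Lambda_*$. Suppose that $n+1<n_*$, that $m$ is summable and that
\begin{equation}\label{eq:psi}
|\nabla\ln\psi|\le\epsilon,\qquad \psi^+\ge e^{-\epsilon}\psi,\qquad \psi-\psi^+\ge2C_1|\nabla\psi| .
\end{equation}
Then
\[
I^+-I\le\sum_jm_j\big(\Lambda\xi_j+C|\zeta|^2_{X_j}\big).
\]
\end{lem}
\begin{proof}
We first let $\epsilon$ be small, $|\Lambda|\ge1$ and $|\Lambda|\delta\le\epsilon$, and we use only $\psi^+\le\psi$ from the last condition in \eqref{eq:psi}. Until the final step, constants do not depend on $\epsilon$ or $\Lambda$. Norms are taken in $\ell^2$.

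Since $|\nabla\ln m|\lesssim\epsilon$, we have $|(m_j/m_{j-k})^{1/2}-1|\le e^{C\epsilon|k|}-1$. Young's inequality thus gives
\begin{equation}\label{eq:comm}
\sum_jm_j\ip r_j^2\lesssim\nrm s^2,\qquad \nrm{m^{1/2}\mathcal Mr-\mathcal Ms}\lesssim\epsilon\nrm s
\end{equation}
for each of the convolutions $\mathcal M$ under consideration. We abbreviate
\[
\Theta^2=\sum_jm_j|\zeta|^2_{X_j},\qquad \Gamma=\sum_j|\nabla\psi_j|e^{\Lambda y_j},\qquad
\mathcal R=(|\Lambda|+\epsilon\Lambda^2)\nrm s^2+\Lambda^2\nrm s\Theta+\Lambda^2\Theta^2 .
\]

By \eqref{eq:step} and \eqref{eq:cons} we have $y_j^+-y_j=d(r)_j+\xi_j+\cO(\ip r_j^2+|\zeta|^2_{X_j})$, and in particular $|\Lambda(y^+-y)|\lesssim\epsilon$. Expanding the exponential yields
\[
\sum_j\psi_je^{\Lambda y_j^+}-\sum_jm_j=\sum_jm_j\Big[\Lambda d(r)_j+\tfrac12\Lambda^2d(r)_j^2+\Lambda\xi_j\Big]+\cO(\mathcal R).
\]
The linear term $d(r)=a\nabla y+\nabla\cC r$ is a discrete derivative. We use
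\[
\nabla e^{\Lambda y}=e^{\Lambda y}\big[\Lambda\nabla y+\tfrac12\Lambda^2(\nabla y)^2(1+\cO(\epsilon))\big]
\]
and sum by parts. Since $\sum_j\psi_j(\nabla e^{\Lambda y})_j=\cO(\Gamma)$, we obtain
\begin{align*}
\Lambda\sum_jm_j(\nabla y)_j&=-\tfrac12\Lambda^2\sum_jm_j(\cK r)_j^2+\cO(\mathcal R+\Gamma),\\
\Lambda\sum_jm_j(\nabla\cC r)_j&=-\Lambda\sum_j(\nabla m)_j(\cC r)_{j+1}=-\Lambda^2\sum_jm_j(\cK r)_j(\cC r)_{j+1}+\cO(\mathcal R+\Gamma).
\end{align*}
The quadratic terms are now exactly those in \eqref{eq:J}, weighted by $m_j$. Moving the weights inside by \eqref{eq:comm} gives
\begin{equation}\label{eq:part1}
\sum_j\psi_je^{\Lambda y_j^+}-\sum_jm_j=\Lambda^2\ip{s,\cJ s}+\Lambda\sum_jm_j\xi_j+\cO(\mathcal R+\Gamma).
\end{equation}

Next, applying $\partial$ to \eqref{eq:step} gives $r_j^+=(\cB r)_j+\cO(\delta\ip r_j+|\zeta|_{X_j})$. Since $m^+=m(1+\cO(\epsilon))$, we find $\nrm{s^+-\cB s}\lesssim\epsilon\nrm s+\Theta$, and hence
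\begin{equation}\label{eq:part2}
\Lambda^2\ip{s^+,\cP s^+}=\Lambda^2\ip{\cB s,\cP\cB s}+\cO(\mathcal R).
\end{equation}
We add \eqref{eq:part1} and \eqref{eq:part2}, apply Lemma \ref{lem:lyap} and use $e^{\Lambda y^+}\ge\frac12e^{\Lambda y}$. For some constant $C_1\ge1$ this gives
\[
I^+-I\le-\gamma_0\Lambda^2\nrm s^2+\Lambda\sum_jm_j\xi_j+C_1(\mathcal R+\Gamma)-\tfrac12\sum_j(\psi_j-\psi_j^+)e^{\Lambda y_j}.
\]
By \eqref{eq:psi}, the last sum absorbs $C_1\Gamma$. We finally fix $\epsilon$ and $\Lambda_*$ so that $C_1(\epsilon+\Lambda_*^{-1})\le\gamma_0/2$. Then $C_1\mathcal R\le\gamma_0\Lambda^2\nrm s^2+C\Theta^2$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:comp} in Proposition \ref{prop:long}]
Take an integer $V\ge16C_1$. Reduce $\delta_0$ so that Lemma \ref{lem:energy} applies and $|\Lambda_*\nabla y|\le\epsilon/(2V)$. Fix $n,t,j,u$ and the sign of $\Lambda$. At time $n+k$, with $0\le k\le t$, we use the weight
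\[
\psi_i(k)=\frac1{1+\Xi_i(k)},\qquad \Xi_i(k)=e^{\epsilon(k-t)}\cosh\big(\epsilon(i-j)/V\big),
\]
and we denote the functional by $I_k$. We have $\psi-\psi^+\ge\frac12\epsilon\Xi\psi^2$ and $|\nabla\psi|\le4\epsilon V^{-1}\Xi\psi^2$, so \eqref{eq:psi} holds. The weight decays at the rate $\epsilon/V$, which makes $m$ summable. Moreover, $\psi_j(t)=\frac12$, while $\psi_i(0)\le2e^{-\epsilon l/V}$ for $|i-j|=Vt+l$. For $n+t<n_*$ it follows that
\[
I_t\ge\tfrac14e^{\Lambda y_j(n+t)},\qquad I_0\lesssim t\max_{|i-j|\le Vt}e^{\Lambda y_i(n)} .
\]
Evaluating all quantities at time $n+k$, we put
\[
\Delta_k=I_k^{-1}\sum_im_i\big(\Lambda\xi_i+C|\zeta|_{X_i}^2\big)
\]
if $n+k<n_*$, and $\Delta_k=0$ otherwise. Lemma \ref{lem:energy} gives $\ln I_{k+1}-\ln I_k\le\Delta_k$. For $n+t<n_*$ we thus have
\begin{equation}\label{eq:logI}
\Lambda y_j(n+t)\le\max_{|i-j|\le Vt}\Lambda y_i(n)+\ln(Ct)+\sum_{k<t}\Delta_k .
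\end{equation}

The positions $X_i$ and the coefficients $m_i/I_k$ are $\cF_{n+k}$-measurable, and the latter sum to at most two. Split $\Delta_k=\Delta'+\Delta''$ into its linear and quadratic parts. Lemma \ref{lem:noise} and Jensen's inequality give
\[
|E_{n+k}\Delta'|\lesssim\sigma^2,\qquad E_{n+k}e^{\kappa(\Delta')^2/\sigma^2}\le2,\qquad E_{n+k}e^{\kappa\Delta''/\sigma^2}\le2 .
\]
By the Cauchy-Schwarz inequality, $E_{n+k}e^{\alpha\Delta_k}\le e^{C\sigma^2(\alpha+\alpha^2)}$ for $0\le\alpha\le\kappa/(2\sigma^2)$. We iterate this bound and apply Markov's inequality, with $\alpha$ a small multiple of $t^{-1/3}\sigma^{-2}$. This yields
\[
P\Big(\sum_{k<t}\Delta_k>C\sigma^2t+t^{2/3}\Big)\le\exp\big[C\sigma^2\alpha^2t-\alpha t^{2/3}\big]\le\exp\big[-\kappa t^{1/3}/\sigma^2\big].
\]
Let $\Omega_T^c$ be the union of these events over $n\le T$, $t\ge1$, $j$ modulo $N$, both signs, and $u$ in a $t^{-1}$-net of $[-\delta,\delta]$. Its probability is at most
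\[
CNT\sum_{t\ge1}te^{-\kappa t^{1/3}/\sigma^2}\lesssim LTe^{-\kappa/(2\sigma^2)} .
\]
On $\Omega_T$, the bound \eqref{eq:comp} for $u$ in the net follows from \eqref{eq:y} and \eqref{eq:logI}. Changing $u$ by $t^{-1}$ changes both sides by $\cO(1)$, so it holds for all $|u|\le\delta$.
\end{proof}

\subsection{Comparison with smooth barriers}\label{sec:bar}

\begin{lem}\label{lem:bar}
Work on $\Omega_T$, with $n+t<n_*$ and $n+t\le T$, and put $R=t^{4/5}$. Let $\varphi\in C^{1,1}(\R\times[0,t])$ have second derivatives of size $\cO(1/R)$, and suppose that
\[
|\varphi_x|\le\delta,\qquad \varphi_s\ge H(\varphi_x),\qquad h(n)\le\varphi(\cdot,0).
\]
Then $h(n+t)\le\varphi(\cdot,t)+C(\sigma^2t+R)$. The corresponding lower bound holds if the last two assumptions are reversed.
\end{lem}
\begin{proof}
Suppose that $h(n+s)\le\varphi(\cdot,s)+A$ on $\Z$. Apply \eqref{eq:comp} over $\tau$ steps with $u=\varphi_x(j,s)$. Taylor's theorem gives
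\begin{align*}
h(n+s+\tau,j)&\le\varphi(j,s)+\tau\varphi_s(j,s)+A+C(\sigma^2\tau+\tau^{2/3}+\tau^2/R)\\
&\le\varphi(j,s+\tau)+A+C(\sigma^2\tau+\tau^{2/3}+\tau^2/R).
\end{align*}
We divide $[0,t]$ into $\cO(t^{2/5})$ blocks of length $\tau\le\lceil t^{3/5}\rceil$ and add the errors. The Lipschitz bounds extend the result from $\Z$ to $\R$. The lower bound is proved in the same way.
\end{proof}

\begin{proof}[Proof of \eqref{eq:long} in Proposition \ref{prop:long}]
Assume first that $n+t\le T$. By \eqref{eq:HL}, the function $w(x,s)=\cW_sh(n)(x)$ is Lipschitz on $\R\times[0,\infty)$ with a uniform constant, and $|w_x|\le\delta$. Each function $-s\ell((y-x)/s)$ is a classical solution of $w_s=H(w_x)$, with second derivatives $\cO(1/s)$. As the supremum in \eqref{eq:HL} is attained, $w$ solves this equation almost everywhere.

For the upper bound, mollify $w$ at scale $R$ in both variables, averaging over later times. The result differs from $w$ by $\cO(R)$ and has second derivatives $\cO(1/R)$. It is a supersolution by Jensen's inequality. After adding $CR$, Lemma \ref{lem:bar} applies and gives $h(n+t)\le w(\cdot,t)+C(\sigma^2t+R)$.

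For the lower bound, fix $y$ and take
\[
\varphi(x,s)=h(n,y)-(s+R)\,\ell\Big(\frac{y-x}{s+R}\Big)-CR .
\]
We have $\varphi(\cdot,0)\le w(\cdot,R)-CR\le h(n)$. Applying Lemma \ref{lem:bar} and taking the supremum over $y$ gives $h(n+t)\ge w(\cdot,t+R)-C(\sigma^2t+R)$, which suffices.

To remove the restriction $n+t\le T$, note that the blocks in Lemma \ref{lem:bar} can be chosen with lengths $\tau\ge t^{3/5}/4$. They then start before time $T+C\tau^{5/3}$. We include these starting times in the union that defines $\Omega_T^c$. This adds a polynomial factor to the sum over block lengths and does not affect the probability bound.
\end{proof}

\section{Deterministic bounds on short timescales}\label{sec:det}

The estimate \eqref{eq:long} is only useful once $t$ exceeds a power of $1/\delta$. On shorter timescales we retain the viscosity. In this section $a$, $\nu$, $\lambda$, $\bt$, $\cA$ and $\cB$ refer to $p=1$. The Cole-Hopf formula
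\begin{equation}\label{eq:CH}
\cV_t\varphi=\frac\nu q\ln\big(G_t*e^{q\varphi/\nu}\big)
\end{equation}
solves $h_t=ah_x+\nu h_{xx}+qh_x^2$. Like $\cW_t$, the semigroup $\cV_t$ preserves order and commutes with translations and with the addition of constants. Both therefore contract supremum distances and do not increase Lipschitz constants. The following pathwise result is a version of the modulation approximation in \cite{DSSS} that only requires a bound on the slope.

\begin{prop}\label{prop:short}
Assume (hX) and put $M=\lceil\delta^{-4/3}\rceil$. For all integers $n\ge0$ and $t\ge1$ with $n+t<n_*$ we have
\begin{align}
\nrm{h(n+t)-\cV_th(n)}_\infty&\lesssim\delta+\delta^{7/3}t,\label{eq:s1}\\
\nrm{r(n+t)}_\infty&\lesssim\nrm{r(n)}_\infty+\delta^{4/3}&&\text{if }t\le M,\label{eq:s2}\\
\nrm{r(n+t)}_\infty&\lesssim\Lip(\cV_Mh(n))+\delta^{4/3}&&\text{if }t=M.\label{eq:s3}
\end{align}
\end{prop}

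We shift time so that $n=0$, and take $t\le M$. Write $z(k)=z^{[1]}(k)-kc(1)\be_0$, whose first component is $h(k)$. By Lemma \ref{lem:step}, the remainder $F(k)=z(k+1)-\cA z(k)$ is $\cO(\delta^2)$. We introduce
\[
u(s)=G_s*h_x(0),\qquad \e_k=\delta k^{-1/2}+\delta^2k^{1/2},
\]
and note that $|u|\le\delta$, $|u_x(s)|\lesssim\delta s^{-1/2}$ and $\delta^2\le\e_k\lesssim\delta$ for $1\le k\le M$. Duhamel's formula for $r(k+1)=\cB r(k)+\partial F(k)$ and \eqref{eq:h1}--\eqref{eq:h2} give
\begin{equation}\label{eq:r}
r(k)=\cB^kr(0)+\cO(\delta^2k^{1/2})=u(k)\be_1+\cO(\e_k),\qquad 1\le k\le t .
\end{equation}
Locally, the solution is thus close to the wave train of period $1+u$. This identifies the quadratic term.

\begin{lem}\label{lem:quad}
For $1\le k<t$ we have $\lambda F_j(k)=q\,u(k,j)^2+\cO(\delta\e_k)$.
\end{lem}
\begin{proof}
Fix $j$ and $k$, and write $u=u(k,j)$ and $p=1+u$. The two sets of coordinates are related by
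\[
z^{[1]}=z^{[p]}+u\bt+(0,w_*),\qquad w_*=\Phi_p-\Phi_1-u\,\partial_p\Phi_p|_{p=1}=\cO(\delta^2).
\]
By \eqref{eq:r} we have $|r_i^{[p]}|\lesssim\e_k(1+|i-j|)$ at time $k$. Lemma \ref{lem:step} at period $p$ therefore gives
\[
z_j^{[p]}(k+1)-c(p)\be_0=(\cA_pz^{[p]}(k))_j+\cO(\delta\e_k).
\]
Since $\cA_p-\cA_1$ annihilates $\be_0$, \eqref{eq:A} allows us to replace $\cA_p$ by $\cA_1$ with the same error. Using \eqref{eq:tangent}, we arrive at
\[
F_j(k)=(H(u)-au)\be_0+(I-A(0))(0,w_*)+\cO(\delta\e_k).
\]
The claim follows from $\lambda A(0)=\lambda$ and $H(u)-au=qu^2+\cO(\delta^3)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:short}]
The function $v(s)=\cV_sh(0)$ has $|v_x|\le\delta$. Duhamel's formula gives $v_x(s)=u(s)+\cO(\delta^2s^{1/2})$. Together with \eqref{eq:r} and $\e_M\lesssim\delta^{4/3}$, this proves \eqref{eq:s3}. The bound \eqref{eq:s2} follows from \eqref{eq:r} and \eqref{eq:h1}.

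Put $\Psi(s)=qG_{t-s}*u(s)^2$. Inserting the estimate for $v_x$ into Duhamel's formula gives
\[
v(t)=G_t*h(0)+\int_0^t\Psi(s)\,ds+\cO(\delta^3t^{3/2}).
\]
On the other hand, $z(t)=\cA^tz(0)+\sum_{k<t}\cA^{t-1-k}F(k)$. We apply \eqref{eq:h3} to the first term. The summands with $k=0$ and $k=t-1$ are $\cO(\delta^2)$, and for the others we use \eqref{eq:h1} and Lemma \ref{lem:quad}. Since $\nrm{G_{l+1}-G_l}_{L^1}\lesssim l^{-1/2}$, we obtain
\[
h(t)=G_t*h(0)+\sum_{k<t}\Psi(k)+\cO\big(\delta+\delta^2t^{1/2}+\delta^3t^{3/2}\big).
\]
As $\Psi'(s)=-2\nu qG_{t-s}*u_x(s)^2=\cO(\delta^2/s)$, the sum and the integral differ by $\cO(\delta^2\ln(2t))$. For $t\le M$ all these errors are $\cO(\delta)$. Iterating over blocks of length $M$ and using that $\cV$ is a contraction, we obtain \eqref{eq:s1}.
\end{proof}

\section{Nonlinear stability}\label{sec:nls}

So far we have assumed that the solution is a $\delta$-train and obtained bounds on its phase. We now use these bounds to improve the assumption.

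\begin{prop}\label{prop:boot}
Assume (hX). On $\Omega_T$ we have, for all integers $n\le T$ with $n<n_*$,
\begin{equation}\label{eq:boot}
\nrm{r(n)}_\infty\lesssim\nrm{r(0)}_\infty+\delta^{9/8}+\sigma\ln(L/\delta).
\end{equation}
\end{prop}

This is proved in \S\ref{sec:dyadic}. The main theorems follow from it once the initial crests have been identified.

\begin{lem}\label{lem:init}
If $\e=\dist(U(0))$ is sufficiently small, then $\dist(S_tU(0))\lesssim\e$ for $0\le t\le1$. In addition, there are an integer $N\le2L$ and a sequence $X(0)$ with $X_{j+N}(0)=X_j(0)+L$ and $\nrm{r(0)}_\infty\lesssim\e$.
\end{lem}
\begin{proof}
Let $\gamma(x)$ attain the infimum in $\dist_x(U(0))$. As $\Phi_1$ has minimal period one, the supremum distance between two translates on a unit interval is comparable to the distance between their shifts modulo $\Z$. Comparing overlapping windows gives $\gamma(x)-\gamma(x')\in\Z+\cO(\e(1+|x-x'|))$, and hence $|U(0)-\Phi_1(\cdot-\gamma(x))|_x\lesssim\e$. Lemma \ref{lem:flow} proves the first claim. It also shows that $Y(0)$ is within $C_0\e$ of $\Phi_1(\cdot-\gamma(x)-c(1))$ in $H^2(x-5,x+5)$, for some constant $C_0$.

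Consider the closed $L$-periodic set of points $x'$ with $\nrm{Y(0)(x'+\cdot)-\Phi_1}_{H^2(-2,2)}\le C_0\e$. Inside $[x-3,x+3]$ it contains the lattice $\gamma(x)+c(1)+\Z$ and lies within $\cO(\e)$ of it. It therefore consists of clusters of diameter $\cO(\e)$ with spacings $1+\cO(\e)$. We let $X(0)$ enumerate their leftmost points.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:whit}]
We may assume that $T$ is an integer. Put $\delta=\eta/C_2$ for a large constant $C_2$. For small $\eta_0$ and $\kappa$ we have $\delta\le\delta_0$, and (hX) holds by Lemma \ref{lem:init}. We work on the part of $\Omega_T$ where $\nrm{\zeta(n,t)}_\infty\le\delta^3$ for all $n\le T$ and $t\in[0,1]$. By Lemma \ref{lem:noise} and Proposition \ref{prop:long}, the probability of its complement obeys \eqref{eq:main}.

Suppose that $n\le T$ and $n<n_*$. Lemma \ref{lem:step}, Proposition \ref{prop:boot} and \eqref{eq:cond} give
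\[
\nrm{r(n+1)}_\infty\lesssim\nrm{r(n)}_\infty+\delta^3\lesssim\kappa\eta+\delta^{9/8}+\kappa\eta(1+\ln C_2).
\]
For given $C_2$, we can take $\eta_0$ and $\kappa$ so small that this implies $\nrm{r(n+1)}_\infty\le\delta$. Thus $n+1<n_*$, and $n_*>T$ by induction.

For $n\le T$, the function $U(n+1)=Y(n)+\zeta(n)$ now satisfies $|U(n+1)-\Phi_1(\cdot-X_j(n))|_{X_j(n)}\lesssim\delta$ for every $j$. Lemma \ref{lem:flow} and the bound on $\zeta$ give $\dist(U(t))\lesssim\delta$ for $1\le t\le T$. For $t\le1$ the same follows from Lemma \ref{lem:init}, provided that $\kappa C_2\le1$. The implied constants do not depend on $C_2$, so for large $C_2$ we obtain $t_{\rm st}(\eta)\ge T$ and the first display of Theorem \ref{thm:whit}. The second display is \eqref{eq:long}, because $\mathcal X(y,t)=y+(n+t)c(1)+\cW_th(n)(y)$.
\end{proof}

\subsection{Bounds for the slope}\label{sec:dyadic}

\begin{lem}\label{lem:reg}
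Let $\mathcal S\in\{\cV,\cW\}$, and let $\varphi$ and $\tilde\varphi$ be $\delta$-Lipschitz with $\nrm{\varphi-\tilde\varphi}_\infty\le\e$. Then
\[
\Lip(\mathcal S_t\varphi)\le\Lip(\tilde\varphi)+2\sqrt{\e/(qt)} .
\]
\end{lem}
\begin{proof}
The function $v=\mathcal S_t\varphi$ satisfies $v''\ge-1/(qt)$ in the sense of distributions. For $\cW$ this follows from \eqref{eq:HL} and $\ell''\le1/q$. For $\cV$ it follows from \eqref{eq:CH}, since $(\ln(G_t*F))''\ge-1/(2\nu t)$ for positive $F$. In addition, $v$ is within $\e$ of $\mathcal S_t\tilde\varphi$, whose Lipschitz constant is at most $\Lip(\tilde\varphi)$. Let $v$ be differentiable at $x$. Moving a distance $l$ in the direction in which $v$ increases, we find
\[
|v'(x)|\,l-\frac{l^2}{2qt}\le\Lip(\tilde\varphi)\,l+2\e .
\]
The choice $l=2\sqrt{\e qt}$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boot}]
For $n<M$ we use \eqref{eq:s2}. For $n\ge M$ we go back in time in dyadic steps, writing
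\[
t_k=2^kM,\qquad n_0=n,\qquad n_{k+1}=\max\{n_k-t_k,0\}.
\]
Let $k_*$ be the first index for which $n_{k+1}=0$ or $t_k\ge N\delta^{-2}$. Then $k_*\lesssim\ln(L/\delta)$. For $0\le k\le k_*$ we define
\[
\varphi_k=\begin{cases}\cV_{n_k-n_{k+1}}h(n_{k+1})&\text{if }t_k\le\delta^{-15},\\ \cW_{n_k-n_{k+1}}h(n_{k+1})&\text{otherwise.}\end{cases}
\]
By \eqref{eq:s1} and \eqref{eq:long}, the errors $\mathcal R_k=\nrm{h(n_k)-\varphi_k}_\infty$ satisfy
\[
\sqrt{\mathcal R_k/t_k}\lesssim\begin{cases}\delta^{7/6}&\text{if }t_k\le\delta^{-15},\\ \sigma+t_k^{-1/10}&\text{otherwise.}\end{cases}
\]
For $k<k_*$ we have $n_k-n_{k+1}=t_k$. Applying Lemma \ref{lem:reg} to $h(n_{k+1})$ and $\varphi_{k+1}$ gives
\[
\Lip(\varphi_k)\le\Lip(\varphi_{k+1})+C\sqrt{\mathcal R_{k+1}/t_{k+1}} .
\]

It remains to consider the largest scale. If $n_{k_*+1}=0$, then $\Lip(\varphi_{k_*})\le\nrm{r(0)}_\infty$. Otherwise the last step has the full length $t_{k_*}\ge N\delta^{-2}$. By periodicity, $h(n_{k_*+1})$ is within $2\delta N$ of an affine function with slope $L/N-1$, and $|L/N-1|\le\nrm{r(0)}_\infty$. Lemma \ref{lem:reg} then gives $\Lip(\varphi_{k_*})\le\nrm{r(0)}_\infty+C\delta^{3/2}$.

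There are $\cO(\ln(1/\delta))$ scales with $t_k\le\delta^{-15}$, and the terms $t_k^{-1/10}$ from the remaining scales sum to $\cO(\delta^{3/2})$. We conclude that
\[
\Lip(\varphi_0)\le\nrm{r(0)}_\infty+C\big(\delta^{7/6}\ln(1/\delta)+\delta^{3/2}+\sigma\ln(L/\delta)\big).
\]
Since $\varphi_0=\cV_Mh(n-M)$, the bound \eqref{eq:boot} follows from \eqref{eq:s3}.
\end{proof}

\subsection{The real line}

\begin{proof}[Proof of Corollary \ref{cor:line}]
Put $L=2\lceil T^2\rceil$. Let $\tilde U$ solve \eqref{eq:spde} on the ring of length $L$, driven by the restriction of $W^Q$ to $[-L/2,L/2]$. Its initial condition is obtained by cutting off $U(0)-\Phi_1$ within unit distance of $\pm L/2$. For small $\sigma$, Theorem \ref{thm:main} applies with $\eta/2$ in place of $\eta$. It shows that $\dist(\tilde U(t))\le\eta/2$ on $[0,T]$, except with probability $KLT\exp[-\kappa\eta^6/(64\sigma^2)]$.

We subtract the two mild formulations. Apart from the Lipschitz terms, they differ only through contributions from $|x|\ge L/2-1$. By the Gaussian kernel bounds, the quantity $\mathcal Y(t)=\sup_xe^{-|x|}E|U-\tilde U|^2(x,t)$ satisfies
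\[
\mathcal Y(t)\lesssim e^{Ct-L/2}+\int_0^te^{C(t-s)}(t-s)^{-1/2}\mathcal Y(s)\,ds .
\]
Hence $\mathcal Y(t)\lesssim e^{Ct-L/2}$. For small $\sigma$ we thus have $E|U-\tilde U|^2\le e^{-L/4}$ on the box $|x|\le T+2$, $t\le T$. The squared contribution of the initial data, which is deterministic, obeys the same bound.

Since $f$, $b$ and $g$ are bounded, Kolmogorov's criterion shows that the remaining part of $U-\tilde U$ has a H\"older norm on this box whose expectation is at most $CT^C$. We combine this with Chebyshev's inequality on a grid of mesh $e^{-L/20}$. It follows that $|U-\tilde U|\le\eta/2$ on the whole box, except with probability $e^{-L/C}$. As $L$ is exponentially large in $1/\sigma$, the result follows.
\end{proof}

\end{document}
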